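\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\HH}{{\mathbf H}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sY}{{\mathcal Y}}
\newcommand{\La}{\Lambda}
\DeclareMathOperator*{\avg}{avg}

\title[The Lerch zeta function for almost all shifts]
{The Lerch Zeta Function for Almost All Shifts: Cancellation in Very Short Sums}
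\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The method of Vinogradov and Korobov gives cancellation in the sums
$\sum_{n\le N}e^{2\pi ina}(n+c)^{-it}$ when $\log N$ is large compared with
$(\log|t|)^{2/3}$. We prove that for almost every $c$ there is cancellation as soon as
$\log N\ge(\log\log|t|)^{33}$, simultaneously for all real $a$ and all large $|t|\ge N$.
This range is best possible apart from the value of the exponent $33$.
For the same $c$ we prove that the Lerch zeta function satisfies
$\zeta(1+it,a,c)\ll(\log|t|)^{1/5+\epsilon}$, in place of the classical exponent $2/3$.
The proof uses an entropy inequality which recovers a sum of many logarithms from its
values on a very short interval.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For real $a$ and $0<c\le1$, the {\em Lerch zeta function} is the analytic continuation of
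\begin{equation}
\zeta(s,a,c):=\sum_{n=0}^\infty e(na)(n+c)^{-s},\qquad e(x):=e^{2\pi ix}.
\end{equation}
Taking $a=0$ gives the Hurwitz zeta function, and taking also $c=1$ gives the Riemann zeta
function. Its functional equations, and its behavior as a function of the real parameters
$(a,c)$, are treated by Lagarias and Li \cite{LL}. Its growth on vertical lines is governed
by the sums
\begin{equation}
Z(N;t,a,c):=\sum_{1\le n\le N}e(na)(n+c)^{-it},\qquad N\le|t|.
\end{equation}

The Riemann hypothesis is false for general $(a,c)$. Garunk\v{s}tis and Steuding \cite{GS}
suggested that the Lindel\"of hypothesis is nevertheless true for all real parameters, and
this question is singled out in \cite[\S1.2]{LL}. It asks for cancellation in $Z$ which does
not deteriorate as $\log|t|/\log N$ grows, although there is no Euler product to account
for it. Here we prove, for almost every $c$ and every $a$, that cancellation persists until
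$N$ is only quasi-polynomial in $\log|t|$.

\subsection{Earlier work}

For short sums the standard estimates are those of Vinogradov \cite{Vi} and Korobov
\cite{Ko}, dating from 1958. In the explicit form of Ford \cite[Theorems 1 and 2]{Fo} they
give, for all $c$, $t\ge3$ and $2\le N\le t$,
\begin{equation}\label{VK}
\Big|\sum_{N<n\le2N}(n+c)^{-it}\Big|\le9.463\,N\exp\Big(-\frac{(\log N)^3}{133.66(\log t)^2}\Big)
\end{equation}
and
\begin{equation}\label{VK1}
|\zeta(1+it,0,c)-c^{-1-it}|\le76.2\,(\log t)^{2/3}.
\end{equation}
The bound \eqref{VK} is trivial unless $\log N\gg(\log t)^{2/3}$. For rational $a$ and $c$
the Lerch zeta function is a combination of Dirichlet $L$-functions, and much more follows
from a zero-free half-plane for these, such as the one recently announced in \cite{OA}.
That route is closed when $c$ is irrational. We know of no published improvement of the
exponent $2/3$ for almost all $c$.

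For one fixed $t$ it is easy to show that $Z$ is small for most $c$. The difficulty is to
handle all $t$ with a single exceptional set. A direct approach needs moments of order
$\log|t|/\log N$, and the oscillatory integrals in such moments can have highly degenerate
stationary points.

\subsection{Sources of the method}

Sections 3 and 4 are related to the restricted projection theorem of Gan, Guo and Wang
\cite{GGW}, and to the subcritical projection estimates of B\'enard and He \cite{BH} and
Lin \cite{Lin}. Those results concern a fixed dimension. We need dimensions as large as a
power of $\log|t|$, and give independent proofs. Section 3 adapts the heat flow proof of the
geometric Brascamp--Lieb inequality (see \cite{BCCT}) and the scaling argument of Barthe
\cite{Ba}. In \S4 a frequency is frozen once and then used at many scales, an idea of
Pramanik and Seeger \cite{PS}. In \S5 we use Vinogradov's diminishing ranges, Chebyshev
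polynomials in the manner of Borwein, Erd\'elyi and K\'os \cite{BEK}, and the planting
argument by which Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ} prove the spread lemma.

\section{Main results}

\begin{theorem}\label{main1}
{\rm (Cancellation in Very Short Sums)}
For almost every $c\in(0,1]$ there is $t_0(c)$ such that the following hold, with absolute
implied constants, for all $|t|\ge t_0(c)$, all $a\in\RR$ and all $2\le N\le|t|$.

(1) We have
\begin{equation}
Z(N;t,a,c)\ll N\,\frac{(\log\log|t|)^{16}}{\sqrt{\log N}}.
\end{equation}

(2) If $\log N\ge(\log|t|)^{2/5}(\log\log|t|)^7$, then $Z(N;t,a,c)\ll N/\log|t|$.
\end{theorem}

In particular $Z=o(N)$ throughout the range
\begin{equation}\label{range}
\log N\ge(\log\log|t|)^{33}.
\end{equation}
For no $c$ can the exponent $33$ be replaced by a number less than $1$. Indeed, Dirichlet's
approximation theorem gives $\tau\in[N,6^NN]$ with every $\tau\log(n+c)$, $n\le N$, within
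$1/6$ of an integer, and then $|Z(N;2\pi\tau,0,c)|\ge N/2$.

\begin{theorem}\label{main2}
{\rm (Growth on the Line $\Re(s)=1$)}
For almost every $c\in(0,1]$, all $a\in\RR$ and all $s=\sigma+it$ with $\sigma\ge1$ and
$|t|\ge t_0(c)$,
\begin{equation}\label{oneline}
\zeta(s,a,c)-c^{-s}\ll(\log|t|)^{1/5}(\log\log|t|)^{19}.
\end{equation}
\end{theorem}

Both theorems include the Hurwitz zeta function. The second has the following consequences
for the functions $L^\pm(s,a,c)=\zeta(s,a,c)\pm e(-a)\zeta(s,1-a,1-c)$ of \cite{LL} and for
the left edge of the critical strip.

\begin{coro}\label{cor}
Let $\epsilon>0$ and $|t|\to\infty$.

(1) For almost every $c\in(0,1)$ and every $a$,
$L^\pm(1+it,a,c)\ll(\log|t|)^{1/5+\epsilon}$.

(2) For almost every $a\in(0,1)$ and every $c\in(0,1)$,
$\zeta(it,a,c)\ll|t|^{1/2}(\log|t|)^{1/5+\epsilon}$.
\end{coro}

These results fall short of the Lindel\"of hypothesis: the savings are logarithmic, and the
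proof does not identify any particular non-exceptional $c$.

The proof compares two statements about the functions $f(x)=\sum_i\log(x+y_i)$ on a very
short interval $I$. In \S3 we show that, for most $I$, a random member of a well separated
family of such functions is determined by its approximate values on $I$. In \S4 we show
that, however a frequency $\tau(x)$ is chosen at each point, few functions on $I$ make the
average of $e(\tau(x)f(x))$ large. In \S5 we show that large exponential sums would produce
too many such functions. In \S6 we deduce the results above.\\

\paragraph{\bf Notation.}
We write $\lg=\log_2$, and $\HH$ is Shannon entropy in bits. The symbol $\avg$ denotes a
normalized sum or integral. Throughout, $L$ is a sufficiently large power of $2$, and
$\sL:=\lg L$. Frequencies $\tau$ lie in $[2^L,2^{2L}]$. The letter $C$ and all implied
constants are absolute. An interval of {\em level} $k$ is a dyadic subinterval of $[1,5]$
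of length $2^{-k}$. The real parameter $r$ and the integer $\ell$ always satisfy
\begin{equation}
\sL^2\le r\le L^{1/4},\qquad \ell=\lfloor L/r\rfloor .
\end{equation}
Let $\sA$ be the set of functions
\[
f_\by(x):=\sum_{i=1}^m\log(x+y_i),\qquad \by\in[0,1]^m,\quad m\le L^2 .
\]
We write $[f]_\nu(x)=f^{(\nu)}(x)/\nu!$. If $f$ is a member of $\sA$, or a difference of two
members, then
\begin{equation}\label{taylor}
|[f]_\nu(x)|\le L^32^\nu\qquad(\nu\ge0,\ \tfrac12\le x\le6).
\end{equation}
An {\em $I$-cluster} is a set of functions any two of which differ by at most $2^{-L/2}$
everywhere on the interval $I$.

\section{Recovering a function from a short interval}

\begin{defi}
A finite set $\sX\subset\sA$ is {\em $(n,D)$-separated}, where $n\ge1$, if for all distinct
$f,f'\in\sX$ and all $x\in[1,5]$ we have
$\max_{\nu\le n}|[f-f']_\nu(x)|\ge2^{-nD}$.
A finitely-valued random variable $\Xi$ {\em locates} a random function $X$ on $I$ if the
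values of $X$ compatible with any one value of $\Xi$ form an $I$-cluster.
\end{defi}

\begin{theorem}\label{recover}
{\rm (Recovery)}
Let $\sL^2\le D\le L^{3/5}$ and $n^2D\sL^4\le Lr$. Let $X$ be uniformly distributed on an
$(n,D)$-separated set $\sX$ with $\lg|\sX|\le L^2$. Then all intervals $I$ of level $\ell$,
apart from a family of total length at most $2^{-D}$, have the following property: if $\Xi$
locates $X$ on $I$, then $\HH(X\mid\Xi)\le2^{-D}$.
\end{theorem}

We measure information by observing $X$ in Gaussian noise. A {\em form} is a positive
semidefinite Hermitian form on the complex span of $\sX$. Given a form $Q$, write
$Q(f)=\|Tf\|^2$ with $T$ linear. Let $Y_Q$ be $TX$ plus an independent standard complex
Gaussian vector, and put
\[
h(Q):=\HH(X\mid Y_Q),\qquad \sE(Q;S):=\EE\,Q\big(X-\EE[X\mid Y_S]\big).
\]
Observing $Y_S$ and $Y_Q$, with independent noises, is equivalent to observing $Y_{S+Q}$.
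Hence $\sE(Q;S)$, which is linear in $Q$, is nonincreasing in $S$. The identity of Guo,
Shamai and Verd\'u \cite{GSV} says that the derivative of mutual information with respect
to the signal-to-noise ratio is the minimum mean square error. Applied conditionally on
$Y_S$, it reads
\begin{equation}\label{immse}
h(S)-h(S+Q)=(\lg e)\int_0^1\sE(Q;S+uQ)\,du .
\end{equation}
So $h(S)-h(S+Q)$ is nonnegative and nonincreasing in $S$, and for any fixed $f$,
\begin{equation}\label{small}
h(S)-h(S+Q)\le2\,\EE\,Q(X-f).
\end{equation}

\begin{lemma}\label{BL}
Let $R_j$ and $R_{j,i}$ be forms, where $1\le j\le d$ and $i$ runs over a finite set.
Suppose that $R_{j,i}\le R_j$ and $\avg_iR_{j,i}=(j/d)R_j$. Then
\[
\avg_i\,h\Big(\sum_{j=1}^dR_{j,i}\Big)\le\frac1d\sum_{j=1}^dh(R_j).
\]
\end{lemma}

\begin{proof}
For any form $S$ we have $\sE(R_{j,i};S+uR_{j,i})\ge\sE(R_{j,i};S+uR_j)$. Averaging over $i$
and using \eqref{immse} gives
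$\avg_i[h(S)-h(S+R_{j,i})]\ge(j/d)[h(S)-h(S+R_j)]$, that is,
\begin{equation}\label{han}
\avg_i\,[h(S+R_{j,i})-h(S+R_j)]\le(1-j/d)\,[h(S)-h(S+R_j)].
\end{equation}
Put $S_j=\sum_{\nu\ge j}R_\nu$ and $T_{j,i}=S_j+\sum_{\nu<j}R_{\nu,i}$ for $1\le j\le d+1$.
Then $T_{j,i}=T_{j+1,i}+(R_j-R_{j,i})$ and $T_{j+1,i}\ge S_{j+1}+R_{j,i}$. Therefore
\[
h(T_{j+1,i})-h(T_{j,i})\le h(S_{j+1}+R_{j,i})-h(S_j).
\]
Sum over $j$ and apply \eqref{han} with $S=S_{j+1}$. This gives
\[
\avg_i\,h(T_{d+1,i})\le h(S_1)+\sum_{j=1}^d\Big(1-\frac jd\Big)[h(S_{j+1})-h(S_j)]
=\frac1d\sum_{j=1}^dh(S_j).
\]
Finally $h(S_j)\le h(R_j)$.
\end{proof}

For a polynomial $p$, let $\|p\|$ be the Euclidean norm of its coefficients.

\begin{lemma}\label{norms}
Let $d\ge2$. There are finitely many points $z_i\in[-d,d]$, a number
$\Gamma=(2d)^{O(d)}$, and positive semidefinite Hermitian forms $N_j$, $N_{j,i}$
$(1\le j\le d)$ on the complex polynomials of degree less than $d$, such that
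$N_{j,i}\le N_j$, $\avg_iN_{j,i}=(j/d)N_j$, and
\[
\Gamma^{-1}\|p\|^2\le N_j(p),\qquad N_{j,i}(p)\le\Gamma\sum_{\nu<j}|[p]_\nu(z_i)|^2 .
\]
\end{lemma}

\begin{proof}
Write $p(z)=(1-\mathrm iz)^{d-1}q\big(\frac{1+\mathrm iz}{1-\mathrm iz}\big)$ with
$q(w)=\sum_{k<d}q_kw^k$. The map $p\mapsto q$ and its inverse have norm at most $C^d$. Let
$d'\in\{d,d+1\}$ be odd, and let $w_i$ run over the $d'$-th roots of unity. These correspond
to the real points $z_i=\tan(\pi i/d')\in[-d,d]$. The Taylor coefficients of order less than
$j$ of $p$ at $z_i$ and of $q$ at $w_i$ determine each other.

Fix $j$. For weights $\omega_k>0$ put $N_j(p)=\sum_k|q_k|^2/\omega_k$. Let $N_{j,i}(p)$ be
the minimum of $N_j$ over polynomials having the same Taylor coefficients of order less than
$j$ as $p$ at $z_i$. Clearly $N_{j,i}\le N_j$. In the coordinates $q_k/\sqrt{\omega_k}$, the
form belonging to $w_0=1$ is given by the orthogonal projection $\Pi$ onto the span of the
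vectors $(k^\nu\sqrt{\omega_k})_k$, $\nu<j$. The other forms are obtained by replacing $q_k$
with $w_i^kq_k$. Averaging over $i$ removes the off-diagonal entries of $\Pi$, so we need
$\Pi_{kk}=j/d$ for every $k$.

For $j=d$ take all $\omega_k=1$. For $j<d$, the Cauchy--Binet formula gives
\[
\Pi_{kk}=\frac{\sum_{\sigma\ni k}\Delta(\sigma)^2\omega^\sigma}
{\sum_\sigma\Delta(\sigma)^2\omega^\sigma}.
\]
Here $\sigma$ runs over the $j$-element subsets of $\{0,\dots,d-1\}$, $\Delta(\sigma)$ is the
Vandermonde determinant, and $\omega^\sigma=\prod_{k\in\sigma}\omega_k$. The denominator is a
proper function on the set $\prod\omega_k=1$. At its minimum all $\Pi_{kk}$ are equal, hence
equal to $j/d$.

For these weights, the sets containing $k$ but not $k'$ have the same total weight as those
containing $k'$ but not $k$. Exchanging $k$ for $k'$ changes $\Delta(\sigma)^2$ by a factor
of at most $d^{2d}$. Hence $\omega_k/\omega_{k'}\le d^{2d}$, and $N_j(p)$ is within a factor
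$(2d)^{O(d)}$ of $\|p\|^2$. The bound for $N_{j,i}(p)$ follows by using the truncated Taylor
expansion of $p$ at $z_i$ as a competitor in the minimum.
\end{proof}

We now work under the hypotheses of Theorem \ref{recover}. For real $P$ and $k\ge D\sL^3$
define
\[
Q_{x,P,k}(f):=\sum_{\nu\ge0}4^{P-\nu k}|[f]_\nu(x)|^2,\qquad
\phi(P,k):=\avg_{x\in[1,5]}h(Q_{x,P,k}).
\]
Thus $\phi(P,k)\le L^2$ is the entropy left after observing $X$ to precision $2^{-P}$ on a
random disc of radius $2^{-k}$.

\begin{lemma}\label{step}
Let $D\sL^3\le k\le P\le L$, $W>0$ and $d=\lceil(P+5D)/(k-1)\rceil$. Then
\[
\phi(P,k+W)\le\frac1d\sum_{j=1}^d\phi(P-jW-Cd\sL,\,k)+2^{-4D}.
\]
\end{lemma}

\begin{proof}
Note that $2\le d\le L$. Fix $x\in[1,5]$ and put $\rho=2^{-k}/(2d)$, $x_i=x+\rho z_i$ and
$p_f(z)=\sum_{\nu<d}[f]_\nu(x)\rho^\nu z^\nu$. Define
\[
R_j(f)=\frac{4^{P-jW}}{2d\Gamma}N_j(p_f),\qquad
R_{j,i}(f)=\frac{4^{P-jW}}{2d\Gamma}N_{j,i}(p_f).
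\]
For $f\in\sX$ and complex $|z|\le2d$, \eqref{taylor} gives
$|f(x+\rho z)-p_f(z)|\le2L^32^{-P-5D}$. By Cauchy's estimate the linear functionals
$[p_f]_\nu(z_i)-\rho^\nu[f]_\nu(x_i)$ obey the same bound on $\sX$. Also
\[
\sum_{\nu<j}\rho^{2\nu}|[f]_\nu(x_i)|^2\le4^{jW-P}Q_{x_i,P,k+W}(f),\qquad
\sum_{\nu<d}4^{-\nu k}|[f]_\nu(x)|^2\le(2d)^{2d}\|p_f\|^2 .
\]
Lemma \ref{norms} therefore gives
\[
\sum_jR_{j,i}\le Q_{x_i,P,k+W}+E,\qquad Q_{x,P-jW-Cd\sL,k}\le R_j+E',
\]
where $E$ and $E'$ are forms bounded by $2^{-9D}$ on $\sX$. By \eqref{small} and Lemma
\ref{BL},
\[
\avg_i\,h(Q_{x_i,P,k+W})\le\frac1d\sum_jh(Q_{x,P-jW-Cd\sL,k})+2^{-8D}.
\]
Now average over $x$. The shifts $x_i-x$ are independent of $x$ and at most $2^{-k}$ in
size, so they change the average on the left by at most $L^22^{-k}$.
\end{proof}

The average loss of precision in Lemma \ref{step} is about $dW/2$, half of the trivial loss
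$dW$. This allows $P$ to grow like $\sqrt k$ instead of $k$.

\begin{proof}[\bf Proof of Theorem \ref{recover}]
Put $\gamma=1/(D\sL)$. Choose scales $k_s=(1+\gamma)^sk_0$, beginning with
$k_0\in[D\sL^3,2D\sL^3]$ and ending exactly at $\ell$. There are at most $2D\sL^2$ of them.
With a large constant $C_1$, set
\[
P_s=\frac L8\Big(\frac{k_s}{\ell}\Big)^{1/2+C_1/\sL}.
\]
Then $P_s/k_s\ge r/8\ge\sL$. We claim that
\begin{equation}\label{barrier}
\phi(P,k_s)\le L^2(P_s/P)^{3D}+(s+1)2^{-4D}\qquad(0<P\le L).
\end{equation}
This is trivial when $P\le P_s$.

For $s=0$ we have $P_0\gg(Lrk_0)^{1/2}\gg nk_0\sL^{1/2}$, so $P_0\ge3nk_0$. If $P\ge P_0$,
separation gives $Q_{x,P,k_0}(f-f')\ge4^{k_0}$ for distinct $f,f'\in\sX$. The member of $\sX$
nearest to the observation then equals $X$, except with probability at most
$2^{L^2}\exp(-4^{k_0-1})$. Fano's inequality gives \eqref{barrier}.

Suppose that \eqref{barrier} holds for $s$, and let $P_{s+1}\le P\le L$. Apply Lemma
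\ref{step} with $k=k_s$ and $W=\gamma k_s\ge\sL^2$. Here $d=(P/k_s)(1+O(1/\sL))$ and
$d\ge\sL$, so
\[
P-jW-Cd\sL=P\big(1-\gamma(j/d+O(1/\sL))\big).
\]
Since $3D\gamma=3/\sL$, we have
\[
\frac1d\sum_{j=1}^d\big(1-\gamma(j/d+O(1/\sL))\big)^{-3D}
=1+3D\gamma\big(\tfrac12+O(1/\sL)\big)\le(P_{s+1}/P_s)^{3D}
\]
if $C_1$ is large enough. This proves \eqref{barrier} for $s+1$.

At the last scale we obtain $\phi(L/4,\ell)\le2^{-2D-1}$. So every $I$ of level $\ell$,
outside a family of total length at most $2^{-D+2}\cdot2^{2D+1}\phi(L/4,\ell)$, contains a
point $x$ with $h(Q)\le2^{-D-1}$, where $Q=Q_{x,L/4,\ell}$. In fact \eqref{barrier} gives
$\phi(L/4,\ell)\le2L^22^{-3D}$, so this total length is at most $2^{-D}$.

Let $f,f'\in\sX$ lie in one $I$-cluster. By \eqref{taylor}, the Taylor polynomial of $f-f'$ at
$x$ of degree $\lceil2r\rceil$ is at most $2^{1-L/2}$ on $I$. After rescaling $I$ to unit
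length, its coefficients are at most $C^r2^{-L/2}$. With \eqref{taylor} for the tail, this
gives $Q(f-f')\le2^{-L/3}$. Now suppose that $\Xi$ locates $X$ on $I$, and take the noise
independent of $(X,\Xi)$. Applying \eqref{small} conditionally on $\Xi$, with $S=0$, gives
\[
\HH(X\mid\Xi)\le\HH(X\mid\Xi,Y_Q)+2^{1-L/3}\le h(Q)+2^{1-L/3}\le2^{-D}.\qedhere
\]
\end{proof}

\section{Counting biased functions}

\begin{theorem}\label{count}
{\rm (Few Biased Functions)}
Let $I$ have level $\ell$. Let $\tau:I\to[2^L,2^{2L}]$ and $w:I\to\mathbb C$ be measurable,
with $|w|\le1$. Then the functions $f\in\sA$ satisfying
\begin{equation}\label{bias}
\Big|\avg_{x\in I}w(x)\,e(\tau(x)f(x))\Big|\ge2^{-L/(5r^2)}
\end{equation}
can be covered by $2^{O(L\sL)}$ $I$-clusters.
\end{theorem}

The trivial bound is $2^{O(Lr)}$. To improve on it we attach to each $f$ a decreasing chain
of intervals, and reconstruct $f$ along this chain, beginning with the smallest interval.

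\begin{proof}
Put $\La=\lfloor L/r^2\rfloor$ and $k_i=\ell+i\La$. Let $i_0\le4r^2$ be the first index with
$k_{i_0}\ge3L$. The {\em children} of an interval of level $k_i$ are its subintervals of
level $k_{i+1}$. Put
\[
\varepsilon=2^{-\La/2},\qquad \eta_i=2^{-\La/4-2}\Big(1+\frac1{i+1}\Big),
\]
so that $\eta_i-\eta_{i+1}\ge2\varepsilon$ for $i\le i_0+5$.

\smallskip
{\em Step 1. Freezing the frequency.}
Split $[2^L,2^{2L}]$ into $L2^{3\La}$ ranges, in each of which
$|\tau-\tau_0|\le2^{-3\La}\tau_0$ for some $\tau_0$ in the range. Split $w$ accordingly. For
one piece $w_0$ and an interval $J\subset I$ of level $k_i$, define
\[
G_f(J)=\avg_Jw_0\,e(\tau f),\qquad A(J)=\avg_J|w_0|,\qquad
V_f(J)=\max\{|G_f(J)|-\eta_iA(J),0\}.
\]
The right side of \eqref{bias} is at least $2^{-\La/4}$, so each $f$ satisfying \eqref{bias}
has $V_f(I)\ge2^{-4\La}$ for some piece. We fix the piece and count these $f$. Note that
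$V_f\le1$, and that $V_f(J)$ is at most the average of $V_f$ over the children of $J$.

\smallskip
{\em Step 2. The chain of intervals.}
Fix $f$ and write $V=V_f$. Suppose that $V(J)\ge2^{-L/2}$, and put $V^*=(1-1/L)V(J)$. For
$0\le v<L$, let $\pi_v$ be the proportion of children $J'$ with
$2^vV^*\le V(J')<2^{v+1}V^*$. Choose $v=v(J)$ to maximize $4^v\pi_v$, and let $\sC_0(J)$ be the
corresponding set of children. For this $v$,
\[
V(J)^2\le\avg_{J'}V(J')^2\le(V^*)^2(1+4L\,4^v\pi_v),
\]
and therefore
\begin{equation}\label{class}
\pi_{v(J)}\ge\frac{4^{-v(J)}}{2L^2},\qquad \avg_{J'}V(J')^2\le5L\,4^{v(J)}V(J)^2 .
\end{equation}
Let $\sC_1(J)$ be a largest subset of $\sC_0(J)$ on which $v(\cdot)$ is constant, and call
the constant $v_1(J)$. Let $\sC_2(J)$ be a largest subset of $\sC_1(J)$ on which $v_1(\cdot)$
is constant, and call the constant $v_2(J)$. Each of these refinements loses a factor of at
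most $L$.

We shall choose $J_0=I$ and $J_{i+1}\in\sC_2(J_i)$ for $i\le i_0+1$. All intervals involved
have $V\ge2^{-4\La-1}$, so the definitions apply. Let $\sD_i$ be the union of the sets
$\sC_1(J')$ over $J'\in\sC_2(J_i)$, and put
\[
u_i=2\big(v(J_i)+v_1(J_i)+v_2(J_i)\big)+8\sL .
\]
By \eqref{class}, the intervals of $\sD_i$, which have level $k_{i+2}$, fill a proportion at
least $2^{-u_i}$ of $J_i$. Each $J\in\sD_i$ satisfies
\begin{equation}\label{flat}
V(J)>0,\qquad \avg_{J'\text{ child of }J}V(J')^2\le2^{u_i-1}V(J)^2 .
\end{equation}

To choose $J_{i+1}$, put $d=d_i=\lceil5L/k_i\rceil\le6r$ and
$W=\lfloor\La/(100d)\rfloor\gg L^{1/4}$. Divide the levels from $k_i$ to $k_{i+1}$,
independently of $f$, into $O(d)$ {\em steps} of length between $W$ and $2W$. Starting from
$J_i$, pass at each step to a subinterval in which $\sD_i$ has the greatest density. We arrive
at an interval $J_{i+1}\in\sC_2(J_i)$. Call a step {\em narrow} if it multiplies the density
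by at least $2^{W/2}$, and {\em broad} otherwise. The density never decreases, so at most
$2u_i/W$ of these steps are narrow.

By construction $v_1(J_i)=v(J_{i+1})$, $v_2(J_i)=v(J_{i+2})$ and
$V(J_{i+1})\ge(1-1/L)2^{v(J_i)}V(J_i)$. Since $V\le1$, it follows that
\begin{equation}\label{sumu}
\sum_{i<i_0}u_i\ll\La+r^2\sL .
\end{equation}
The {\em type} of $f$ consists of $J_{i_0}$, the integers $u_i$, and the list of narrow steps.
There are $O(r^3)$ steps in all, so there are $2^{O(L)}$ types. We now fix the type. This
fixes the whole chain, although the sets $\sD_i$ still depend on $f$.

\smallskip
{\em Step 3. Polynomial approximation.}
Write $\|g\|_J=\tau_0\sup_J|g|$, and measure diameters on $J$ in this norm. Fix $i<i_0$. Let
$J$ have level at least $k_i$, and let $g$ be a difference of two members of $\sA$. By
\eqref{taylor}, $g$ is on $J$ a polynomial of degree less than $d$ plus a remainder $R$ with
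$|J|^\nu\|R^{(\nu)}\|_J\le2^{-L}$ for $\nu=0,1,2$. Markov's inequality and Chebyshev's bound
for the growth of a polynomial give
\begin{align}
|J|^\nu\|g^{(\nu)}\|_J&\le L^2(\|g\|_J+1)&&(\nu=1,2),\label{markov}\\
\|g\|_J&\le2^{\La/9}(\|g\|_{J'}+1)&&(J'\subset J,\ |J'|\ge2^{-2W}|J|).\label{cheb}
\end{align}
Specifying values at $d$ equally spaced points to within $2^{y-\La}/\tau_0$ also shows the
following.
\begin{itemize}
\item[$(*)$] If $y\ge\La$, a subset of $\sA$ of diameter at most $2^{y+\La}$ on $J$ splits
into $2^{O(d\La)}$ sets of diameter at most $2^y$ on $J$.
\end{itemize}

\smallskip
{\em Step 4. Reconstruction.}
For $k_i\le l\le k_{i+1}$ put $y(l)=k_{i+2}-l+\La/4$. We ascend from $J_{i+1}$ to $J_i$,
refining a partition of our functions so that each cell has diameter at most $2^{y(l)}$ on
the interval of level $l$ in the chain. We begin with diameter $2^{5\La/4}$ on $J_{i+1}$ and
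end with $2^{9\La/4}$ on $J_i$. One use of $(*)$ then restores the diameter $2^{5\La/4}$, ready
for the next value of $i$. On $J_{i_0}$ each $\tau_0f$ varies by at most $1$, so the process
can start with $2^{3L}$ cells.

Consider a step from $K'$, of level $l'$, to $K\supset K'$, of level $l$. Put
$\kappa=k_{i+2}-l\in[\La,2\La]$. By \eqref{cheb}, each current cell has diameter at most
$2^{\kappa+3\La/8}$ on $K$. If the step is narrow we use $(*)$, which splits each cell into
$2^{O(d^2W)}$ parts. We claim that if the step is broad, then $2^{2du_i+1}$ parts suffice.

Fix a cell, a member $f_0$ of it, and an interval $J\subset K$ of level $k_{i+2}$ with left
endpoint $x_J$. Let $J^{(h)}$, $0\le h<2^\La$, be its children in order. For $f$ in the cell
put $g=f-f_0$ and $\theta_f=2^{-k_{i+3}}\tau_0g'(x_J)$. By \eqref{markov} and Step 1, the three
quantities
\[
|\theta_f|,\qquad |J|^2\|g''\|_K,\qquad |(\tau-\tau_0)g|
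\]
are $O(L^22^{-5\La/8})$, the last at points of $K$ where $w_0\ne0$. At such points of
$J^{(h)}$ we therefore have $\tau g=\tau_0g(x_J)+h\theta_f+O(L^22^{-5\La/8})$. Hence
\[
\big|G_f(J^{(h)})-e(\tau_0g(x_J)+h\theta_f)\,G_{f_0}(J^{(h)})\big|\le\varepsilon A(J^{(h)}).
\]
Let $\xi_h$ be obtained from $G_{f_0}(J^{(h)})$ by reducing its modulus by
$(\eta_{i+3}+\varepsilon)A(J^{(h)})$, stopping at zero. The numbers $\xi_h$ do not depend on
$f$. For every $f$ in the cell they satisfy $|\xi_h|\le V_f(J^{(h)})$ and
\[
\Big|\avg_h\xi_h\,e(h\theta_f)\Big|\ge|G_f(J)|-(\eta_{i+3}+2\varepsilon)A(J)
\ge|G_f(J)|-\eta_{i+2}A(J).
\]
If $J$ belongs to the set $\sD_i$ attached to $f$, then \eqref{flat} gives
\[
\Big|\avg_h\xi_h\,e(h\theta_f)\Big|^2\ge2^{1-u_i}\avg_h|\xi_h|^2>0 .
\]
By the large sieve inequality \cite{MV}, the sum of $|\avg_h\xi_he(h\theta)|^2$ over points
$\theta$ that are $2^{-\La}$-separated modulo $1$ is at most $2\avg_h|\xi_h|^2$. Since
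$|\theta_f|<1/4$, we conclude:
\begin{itemize}
\item[$(**)$] The numbers $\theta_f$, for $f$ in the cell with $J\in\sD_i$, are covered by
$2^{u_i}$ intervals of length $2^{1-\La}$.
\end{itemize}

Let $\sG$ be a finite subset of the cell whose members are at mutual distance greater than
$2^{y(l)-1}$ on $K$. Take $f\in\sG$. Because the step is broad, each subinterval of level $l'$
contains a proportion at most $2^{-W/2}$ of the members of $\sD_i$ lying in $K$. So, with
probability at least $1-3d^22^{-W/2}\ge1/2$, $d$ independent random such members are at mutual
distance at least $2^{-2W}|K|$. Also $\sD_i$ has density at least $2^{-u_i}$ in $K$. By
averaging, there is one $d$-tuple of intervals in $K$, separated in this way, which lies in
$\sD_i$ for a proportion at least $2^{-du_i-1}$ of the $f\in\sG$.

Suppose that $|\sG|>2^{2du_i+1}$. By $(**)$, two members of $\sG$ then have a difference $g$
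with $\tau_0|K|\,|g'|\le2^{\kappa+1}$ at all $d$ left endpoints. Lagrange interpolation gives
\[
|K|\,\|g'\|_K\le d\,2^{2Wd}(2^{\kappa+1}+1)+1\le2^{\kappa+\La/8}.
\]
Hence $\|g\|_K\le\|g\|_{K'}+2^{\kappa+\La/8}\le2^{y(l)-W}+2^{y(l)-\La/8}<2^{y(l)-1}$, a
contradiction. Taking $\sG$ maximal proves the claim.

\smallskip
{\em Step 5. The count.}
For each $i$, the narrow steps and the broad steps each contribute $O(d_i^2u_i)$ to the
logarithm of the number of cells. Now $k_i\ge(i+1)\La$, so $d_i\La\ll L/(i+1)$. By
\eqref{sumu}, the logarithm of the final number of cells is
\[
\ll L+\sum_{i<i_0}(d_i\La+d_i^2u_i)\ll L\sL+r^2(\La+r^2\sL)\ll L\sL .
\]
Two members of a final cell differ on $I$ by at most $2^{5\La/4}/\tau_0\le2^{-L/2}$.
\end{proof}

\section{Exponential sums at almost all points}

For a finite set $B\subset[0,1]$ put
\[
\beta(x;B)=\beta(x;B,\alpha,\tau):=\avg_{y\in B}e\big(\alpha y+\tau\log(x+y)\big).
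\]
Given a positive integer $U\le2^L$, put $\sY(U')=\{h/(LU):0\le h<U'\}$ for integers
$1\le U'\le U$.

\begin{defi}
A pair $(U,\lambda)$ is {\em admissible} if there is a set $E\subset[1,5]$ of measure
$O(L^{-5})$ with the following property. For every $x\in[1,5]\setminus E$, $\alpha\in\RR$ and
$\tau\in[2^L,2^{2L}]$ there is $U'\le U$ with $|\beta(x;\sY(U'))|\le\lambda$.
\end{defi}

In the proofs below, $E$ is the set of $x$ at which this property fails. It is relatively
open, and we fix measurable functions $\alpha(x)$ and $\tau(x)$ on it for which
$|\beta(x;\sY(U'))|>\lambda$ for all $U'\le U$. An interval $I$ of level $\ell$ is
{\em heavy} if $|E\cap I|\ge L^{-5}|I|$. To prove admissibility it suffices to show that the
heavy intervals have total length $O(L^{-5})$.

\begin{lemma}\label{many}
Let $I$ be heavy, $m\le L$, $B_1,\dots,B_m\subset\sY(U)$ and $\mu\ge2^{-L/(10r^2)}$. There is
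a set $\sF\subset B_1\times\dots\times B_m$, of density at least
\[
\avg_{x\in E\cap I}\prod_{i=1}^m|\beta(x;B_i)|-\mu,
\]
such that the functions $f_\by$, $\by\in\sF$, are covered by $2^{O(L\sL)}$ $I$-clusters.
\end{lemma}

\begin{proof}
Choose $w(x)$ of modulus one with $w\prod\beta=\prod|\beta|$, and put
\[
F(\by)=\avg_{x\in E\cap I}w(x)\,e\Big(\alpha(x)\sum_iy_i+\tau(x)f_\by(x)\Big).
\]
Then $|F|\le1$ and $\avg_\by F=\avg_x\prod|\beta|$. So $\sF=\{|F|\ge\mu\}$ has the stated
density. The sum $\sum y_i$ takes at most $mU$ values. For each value apply Theorem
\ref{count} with the amplitude $1_E\,w\,e(\alpha\sum y_i)$, noting that
$L^{-5}\mu\ge2^{-L/(5r^2)}$.
\end{proof}

To verify separation we use the identity $[f_\by]_\nu(x)=\pm\nu^{-1}\sum_iv_i^\nu$, where
$v_i=1/(x+y_i)$ and $\nu\ge1$. Let $p(v)$ be a polynomial of degree at most $n$, and let
$\|p\|_1$ be the sum of the moduli of its coefficients. For two tuples of equal length,
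\begin{equation}\label{test}
\max_{\nu\le n}|[f_\by-f_{\by'}]_\nu(x)|\ge
\frac1{n\|p\|_1}\Big|\sum_ip(v_i)-\sum_ip(v_i')\Big| .
\end{equation}
We also use that $|y-y'|/36\le|v-v'|\le|y-y'|$ for $x\in[1,5]$ and $y,y'\in[0,1]$.

\begin{prop}\label{long}
There is an admissible pair $(U,1/L)$ with $\lg U\le3L^{2/5}\sL^6$.
\end{prop}

\begin{proof}
Take
\[
r=L^{1/5},\quad k=\lfloor L^{3/10}\sL^{-2}\rfloor,\quad m=k^2,\quad D=10m\sL,\quad
q=\lceil L^{1/10}\sL^8\rceil,\quad U=2^{2kq}.
\]
For $0\le j<k$, divide $\sY(2^{-jq}U)$ into $L^2$ equal blocks of consecutive points. A
{\em configuration} is a choice, for each $j$, of $k$ pairwise non-adjacent blocks, none of
them the first. It consists of $m$ blocks $B_1,\dots,B_m$, each with at least $2^{kq}$ points.
There are at most $2^{2m\sL}$ configurations.

We first show that, for each configuration, the functions $f_\by$ with $\by\in\prod B_i$ are
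distinct and $(6k,D)$-separated. Let $\by\ne\by'$. Let $j$ be the least index for which they
differ in one of the $k$ blocks belonging to $j$, say $y_i\ne y_i'$. Use the variable
$s=2^{jq}L(1/x-v)$. It lies in $[0,1]$ on the blocks belonging to $j$, and in $[0,2^{-q}]$ on
the blocks belonging to larger indices. Take
\[
p=s^{4k}(s-s_i')\prod_{l}(s-s_l)(s-s_l'),
\]
where $l$ runs over the other $k-1$ blocks belonging to $j$. In \eqref{test}, the terms from
smaller indices cancel. The terms from $j$ vanish, except the one at $s_i$, which has modulus
at least $(36L^2)^{-6k}(36U)^{-1}\ge U^{-3/2}$. Each remaining term has modulus at most
$2^{-4kq}=U^{-2}$. As a polynomial in $v$, we have $\|p\|_1\le U^{6k}$. So the right side of
\eqref{test} is at least $U^{-7k}\ge2^{-6kD}$, as required.

Since $(6k)^2D\sL^4\le Lr$, Theorem \ref{recover} applies to each configuration. The intervals
that are exceptional for some configuration have total length at most
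$2^{2m\sL-D}\le L^{-5}$. We show that no other interval $I$ is heavy.

Suppose that it is. For $x\in E$ and each $j$, at least $L/2$ of the $L^2$ blocks have
$|\beta|\ge1/(2L)$. So some configuration consists entirely of such blocks. By pigeonholing,
one configuration satisfies
\[
\avg_{x\in E\cap I}\prod_i|\beta(x;B_i)|\ge2^{-2m\sL}(2L)^{-m}\ge2^{-4m\sL}.
\]
Lemma \ref{many}, with $\mu=2^{-5m\sL}$, gives a set $\sF$ of density at least $\mu$. We have
$\lg|\sF|\ge k^3q-5m\sL\gg L\sL^2$. Hence $\sF$ is partitioned into at most $|\sF|/2$
clusters. Let $\by$ be uniform on $\prod B_i$. Let $\Xi$ be its cluster if $\by\in\sF$, and
$\by$ itself otherwise. Then $\Xi$ locates $f_\by$ on $I$, while
$\HH(f_\by\mid\Xi)\ge\mu>2^{-D}$. This contradicts Theorem \ref{recover}.
\end{proof}

For shorter sums the set $\sF$ is too sparse for this argument. We use instead that a typical
longer tuple contains a substantial part of some member of $\sF$.

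\begin{prop}\label{short}
Let $b$ be an integer with $\sL^{32}\le b\le L^{1/2}$, and put $\lambda=\sL^{16}/\sqrt b$.
There is an admissible pair $(U,\lambda)$ with $U\le L^32^b$.
\end{prop}

\begin{proof}
Take
\[
r=\sqrt b/\sL^3,\quad m=\lceil L\sL^3/b\rceil,\quad M=\lceil16m/\lambda\rceil,\quad
D=\sL^2,\quad U=2M\,2^b .
\]
Then $m\le L$, $b\le M\le L^2$ and $Mb\ll Lr\sL^{-10}$. Divide $\sY(U)$ into $2M$ blocks of
$2^b$ consecutive points. For $x\in E$, the average of $|\beta|$ exceeds $\lambda$ either over
the even blocks or over the odd blocks. We treat the two corresponding parts of $E$
separately. So we may assume that $B_1<\dots<B_M$ are the blocks of one parity, and that
\begin{equation}\label{mean}
\avg_{1\le i\le M}|\beta(x;B_i)|\ge\lambda\qquad(x\in E).
\end{equation}

{\em Separation.}
Let $\by\ne\by'$ in $B_1\times\dots\times B_M$, and let $i$ be the first index at which they
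differ. Use the variable $s=L(1/x-v)\in[0,1]$. Then $|s_i-s_i'|\ge1/(36U)$, and for $l>i$ both
$s_l$ and $s_l'$ are at least $s_i+(l-i)/(72M)$. Put $\delta=b/(72M)$. Let $T(s)$ be the
Chebyshev polynomial of degree $n_0$ for the interval $[s_i+\delta,s_i+\delta+1]$, so that
$|T|\le1$ there and $|T(s_i)|\ge2^{n_0\sqrt\delta-1}$. Take
\[
p=T(s)\,(s-s_i')\prod_{i<l<i+b,\ l\le M}(s-s_l)(s-s_l').
\]
In \eqref{test} the terms with $l<i$ cancel, and those with $l\ge i+b$ have modulus at most
$1$. The only other nonzero term is the one at $s_i$. Its modulus is at least
\[
2^{n_0\sqrt\delta-1}(36U)^{-1}(72M)^{-2b}\ge2M+1
\]
if $n_0=\lceil C\sL\sqrt{Mb}\,\rceil$. The degree of $p$ is at most
$n:=n_0+2b\ll\sL\sqrt{Mb}$, and $\|p\|_1\le2^{O(n\sL)}$. So the $2^{Mb}$ functions $f_\by$ are
distinct and $(n,D)$-separated. Since $n^2D\sL^4\ll Lr\sL^{-2}$, Theorem \ref{recover}
applies. It remains to show that no non-exceptional interval $I$ is heavy. Suppose that one
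is.

\smallskip
{\em A set of partial tuples.}
A {\em partial tuple} is an $m$-element set $\sigma\subset\{1,\dots,M\}$ together with a point
of $\prod_{i\in\sigma}B_i$. Draw $\sigma$ at random, one index at a time. By \eqref{mean}, at
each draw the conditional mean of $|\beta(x;B_i)|$ is at least $\lambda-m/M\ge\lambda/2$. Thus
\[
\avg_\sigma\prod_{i\in\sigma}|\beta(x;B_i)|\ge(\lambda/2)^m\qquad(x\in E).
\]
Apply Lemma \ref{many} for each $\sigma$ with $\mu=\frac12(\lambda/2)^m$. This is allowed
because $\lg(1/\mu)\le m\sL\le L/(10r^2)$. We obtain a set $\sF$ of partial tuples with
\begin{equation}\label{sizeF}
|\sF|\ge\tfrac12(\lambda/2)^m\tbinom Mm2^{mb}\ge2^{mb+2m}.
\end{equation}
For each $\sigma$, the functions attached to the members of $\sF$ with index set $\sigma$ lie
in $2^{O(L\sL)}$ clusters.

\smallskip
{\em Planting.}
Let $S$ be uniform on $\sF$, with index set $\sigma$. Complete $S$ to a full tuple $\mathbf z$
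by choosing the other coordinates independently and uniformly. Let $S'$, with index set
$\sigma'$, be a conditionally independent copy of $S$ given $\mathbf z$. Then $S'\in\sF$, and
$S'$ agrees with $\mathbf z$ on $\sigma'$. By \eqref{sizeF},
\[
\HH(\sigma'\mid\sigma)\ge\HH(\sigma\mid\mathbf z)=\HH(\sigma,\mathbf z)-\HH(\mathbf z)
\ge\lg|\sF|+(M-m)b-Mb\ge2m .
\]
Describing first $\sigma'\cap\sigma$ and then $\sigma'\setminus\sigma$ shows that
$\HH(\sigma'\mid\sigma)\le m+\EE|\sigma'\setminus\sigma|\lg M$. Hence
\begin{equation}\label{fresh}
\EE|\sigma'\setminus\sigma|\ge m/(2\sL).
\end{equation}

Obtain $\by$ from $\mathbf z$ by resampling the coordinates in $\sigma$ independently and
uniformly. Then $\by$ is uniform on $\prod B_i$ and independent of $S$. It agrees with $S'$ on
$\sigma'\setminus\sigma$, and so
\[
f_\by(x)=f_{S'}(x)-\sum_{i\in\sigma\cap\sigma'}\log(x+S_i)
+\sum_{i\notin\sigma'\setminus\sigma}\log(x+y_i).
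\]
Let $\Xi$ consist of $\sigma'$, the cluster of $f_{S'}$, and the coordinates $y_i$ with
$i\notin\sigma'\setminus\sigma$. Conditionally on each value of $S$, the variable $\Xi$ locates
$f_\by$ on $I$. Theorem \ref{recover} therefore gives
\[
Mb-1\le\HH(\Xi\mid S)\le m\lg M+O(L\sL)+\big(M-\EE|\sigma'\setminus\sigma|\big)b .
\]
With \eqref{fresh} this yields $mb\ll(m+L)\sL^2\ll L\sL^2$, contradicting $mb\ge L\sL^3$.
\end{proof}

\section{Application to the Lerch zeta function}

\begin{lemma}\label{transfer}
Let $(U,\lambda)$ be admissible and let $N\ge LU$ be an integer. For all $c\in(0,1]$ outside a
set of measure $O(L^{-4})$,
\[
\sum_{N<n\le N'}e\big(an+\tau\log(n+c)\big)\ll(\lambda+L^{-1})N
\]
for all $N'\le2N$, $a\in\RR$ and $\tau\in[2^L,2^{2L}]$.
\end{lemma}

\begin{proof}
Put $q=\lfloor N/(LU)\rfloor$ and $x_n=(n+c)/(qLU)$. Then $x_n\in[1,5]$ for $N<n\le2N$. The
number of these $n$ with $x_n\in E$, integrated over $c$, is at most $qLU|E|\ll NL^{-5}$. So
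this number is at most $N/L$ outside a set of $c$ of measure $O(L^{-4})$.

With $\alpha=aqLU$, the sum over the progression $n,n+q,\dots,n+(U'-1)q$ has modulus
$U'|\beta(x_n;\sY(U'))|$. Run through each residue class modulo $q$ from left to right. If the
current term $n$ has $x_n\in E$, remove that one term. Otherwise remove a progression starting
at $n$ for which $|\beta|\le\lambda$. Stop when fewer than $U$ terms remain in the class. The
whole sum has modulus at most $N/L+\lambda N+qU$, and $qU\le N/L$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main1}]
For each large power of two $L$, consider $N=2^\nu$ with $\nu\le3L$. If
$\nu\ge4L^{2/5}\sL^6$, apply Lemma \ref{transfer} with the pair from Proposition \ref{long}.
If $2\sL^{32}\le\nu<4L^{2/5}\sL^6$, apply it with the pair from Proposition \ref{short} for
$b=\lfloor\nu/2\rfloor$. In both cases $N\ge LU$. The excluded values of $c$ have total measure
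$O(L^{-3})$. By the Borel--Cantelli lemma, almost every $c$ is excluded for only finitely many
$L$.

Fix such a $c$. For large $|t|$ choose $L$ with $|t|/2\pi\in[2^L,2^{2L}]$, so that
$L\asymp\log|t|$ and $|t|\le2^{3L}$. Conjugating if necessary, we obtain, for all $a$,
$1\le\nu\le3L$ and $N'\le2^{\nu+1}$,
\begin{equation}\label{dyadic}
2^{-\nu}\sum_{2^\nu<n\le N'}e(na)(n+c)^{-it}\ll
\begin{cases}\sL^{16}\nu^{-1/2}&\text{if }\nu<4L^{2/5}\sL^6,\\
L^{-1}&\text{if }\nu\ge4L^{2/5}\sL^6.\end{cases}
\end{equation}
For $\nu<2\sL^{32}$ this is trivial. Both parts of the theorem follow by splitting the sum
dyadically and estimating the terms with $n\ll\sqrt N$ trivially.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main2}]
By \eqref{dyadic} and partial summation, for $Y\le|t|$,
\[
\sum_{1\le n\le Y}e(na)(n+c)^{-1-it}\ll1+\sum_{\nu<4L^{2/5}\sL^6}\sL^{16}\nu^{-1/2}
\ll L^{1/5}\sL^{19}.
\]
For $Y>|t|$ we may assume that $|a|\le1/2$. On $x\ge|t|$, the function
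$F(x)=ax-(t/2\pi)\log(x+c)$ has a monotone derivative of modulus at most $2/3$. So sums of
$e(F(n))$ over intervals there equal the corresponding integrals up to $O(1)$
\cite[Lemma 4.8]{Ti}. By partial summation,
\[
\sum_{|t|<n\le Y}\frac{e(F(n))}{n+c}=\int_{|t|}^Y\frac{e(F(x))}{x+c}\,dx+O(1).
\]
After the substitution $x+c=e^u$, the phase has the monotone derivative $ae^u-t/2\pi$. Its
modulus is at least $|t|/4\pi$ outside an interval of length at most $\log3$, so the integral
is $O(1)$.

Thus all partial sums at $1+it$ are bounded by the right side of \eqref{oneline}. Partial
summation gives \eqref{oneline} for $\sigma>1$, and continuity gives it for $\sigma=1$.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
For (1), apply Theorem \ref{main2} with the shifts $c$ and $1-c$. For (2), use Lerch's
transformation formula \cite[\S5]{LL}, which for $0<a,c<1$ reads
\[
\zeta(1-s,a,c)=\frac{\Gamma(s)}{(2\pi)^s}\Big\{e^{\pi is/2}e(-ac)\,\zeta(s,1-c,a)
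+e^{-\pi is/2}e(c(1-a))\,\zeta(s,c,1-a)\Big\}.
\]
Take $s=1-it$, and apply Stirling's formula and Theorem \ref{main2} with the shifts $a$ and
$1-a$.
\end{proof}

\end{document}
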